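\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\begin{center}
{\Large\bf Destabilizing effect of Galilean invariance: unbounded solutions of the 2D Navier-Stokes equations with small bounded initial velocity}

\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a solution of the unforced Navier-Stokes equations on the plane with bounded initial velocity need not stay bounded. For every viscosity there are smooth, arbitrarily small data for which the maximal speed grows at least like $\log t$. This behavior is generic in the sense of Baire. A generic solution also approaches every uniform flow, locally in space and along a sequence of times, and this remains true among data vanishing at infinity. On a torus or in a bounded domain the maximal speed can be amplified by a factor of order $\log(1/\nu)$. On the torus this happens even when a large average velocity makes one solution globally attracting. The proofs use explicit families of nested vortices, which also give unbounded solutions of the Euler equations.
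\end{abstract}

\section{Introduction}

Consider the incompressible Navier-Stokes equations in dimension two
\begin{equation}\label{eq:ns}
 u_t+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \dv u=0,
\end{equation}
where $\nu>0$. For $f=0$ they are invariant under the Galilean transformations $u(t,x)\mapsto u(t,x-\alpha t)+\alpha$. On a torus the average velocity $\alpha$ is conserved, and every unforced solution converges to it. Cyranka and Zgliczy\'nski \cite{CZ} showed that a large non-resonant $\alpha$ restores this picture for any smooth force with zero average: one solution close to $\alpha$ attracts all the others (see also \cite{CMTZ}). Their method starts from an absorbing set, which depends on the size of the torus.

We ask what remains true regardless of that size. The natural setting is the plane with bounded velocity fields, a class that contains the periodic flows of all periods. The average velocity is then a local quantity and can evolve. Even for $f=0$ the most basic question about the long-time behavior has been open: \emph{does a bounded initial velocity generate a solution that is bounded uniformly in time?}

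The answer is no. For all $\nu>0$ and $A>0$ we find a smooth initial velocity with $\|u_0\|_\infty\le A$ such that
\begin{equation}\label{eq:intro}
 \|u(t)\|_\infty\ge cA\log\left(2+\frac{A^2t}{\nu}\right)\qquad\text{for all } t\ge0,
\end{equation}
where $c>0$ is an absolute constant. Since $A$ is arbitrary, the state of rest and every uniform flow are Lyapunov unstable in $L^\infty(\R^2)$, at any viscosity. Moreover, \eqref{eq:intro} holds for generic data, and a generic solution comes arbitrarily close, on any given disc, to every constant velocity. A solution on a torus has one average velocity, whereas a generic solution on the plane visits all of them.

The growth comes from Galilean invariance itself. A radial vortex placed in a rigidly rotating region is carried around without deformation. Its core may again rotate rigidly and carry a smaller vortex, and so on. As in a system of epicycles, the velocity of the innermost center is a sum of $n$ rotating unit vectors. We arrange that they cancel at time $0$ and are parallel at time $T$. Without viscosity this is an exact solution. With viscosity we let each vortex evolve by the heat equation, so that the vortices interact only through Gaussian tails. These are small enough to beat any instability of the configuration, even when $n$ is of order $\log T$.

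Earlier work on the problem gives upper bounds. Local solvability for bounded data was proved by Giga, Inui and Matsui \cite{GIM}. Giga, Matsui and Sawada \cite{GMS} obtained global solutions, with a double exponential bound on the velocity. Sawada and Taniuchi \cite{ST} reduced it to a single exponential. The best known bound, linear in $t$, comes from the work of Zelik \cite{Z}; see Gallay's account \cite{G}. On the cylinder $\T\times\R$, Gallay and Slijep\v{c}evi\'c \cite{GS} proved that all unforced solutions are uniformly bounded. The corresponding question on the plane is discussed in \cite{G,GS}, and to our knowledge no unbounded solution was known. We do not determine the optimal growth rate, which lies between $\log t$ and $t$.

Two of our ingredients have precedents. Placing compactly supported vortices in regions where the ambient flow is a rigid motion is a known device. With translations it was used to build quasi-periodic Euler flows by Crouseilles and Faou \cite{CF} and by Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT}. The idea that bounded gains of velocity on a geometric sequence of scales add up to a logarithm appears, for minimizers in a prescribed potential, in the work of Khanin, Khmelev and Sobolevskii \cite{KKS}. Here the acceleration has to be supplied by the pressure of an unforced viscous fluid.

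The paper is arranged as follows. Section~\ref{sec:basic} recalls the Cauchy theory and proves three elementary lemmas. The nested vortices are constructed in Section~\ref{sec:nested}. Section~\ref{sec:plane} treats the plane, and the main result is Theorem~\ref{thm:main}. In Section~\ref{sec:torus} we return to the setting of \cite{CZ} and show that the attraction found there is not uniform in the Reynolds number (Theorem~\ref{thm:torus}). Section~\ref{sec:euler} concerns the Euler equations.

\subsection{Notation}

We identify $\R^2$ with $\mathbb{C}$, so multiplication by $i$ is the rotation by a right angle and $\nabla^\perp=i\nabla$. The closed disc with center $c$ and radius $r$ is $B(c,r)$, and $\|\cdot\|_p$ is the $L^p$ norm in space. The heat kernel is $\Gamma_t(z)=(4\pi t)^{-1}e^{-|z|^2/4t}$, and $\mathbb{P}$ is the Leray projection. Unless stated otherwise, $C$ denotes absolute constants.

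By $\D$ we denote the smooth, compactly supported, divergence-free fields, and by $C_{0,\sigma}$ the closure of $\D$ in the supremum norm. Its elements vanish at infinity. We set
\[
 \B_A=\{u_0\in L^\infty(\R^2)\ |\ \dv u_0=0,\ \|u_0\|_\infty\le A\}.
\]
With the weak-$*$ topology this is a compact metrizable space. A set is \emph{residual} if it contains a countable intersection of open dense sets.

If $u$ solves \eqref{eq:ns} with viscosity $1$ and $f=0$, then for $a>0$ the field
\begin{equation}\label{eq:scaling}
 a\,u\left(\frac{a^2t}{\nu},\frac{ax}{\nu}\right)
\end{equation}
solves it with viscosity $\nu$. Except in Section~\ref{sec:torus} and Lemma~\ref{lem:compare}, we take $f=0$.

\section{Basic estimates for bounded solutions}\label{sec:basic}

\subsection{Mild solutions}

On the plane a solution always means a mild solution, that is, a solution of
\begin{equation}\label{eq:mild}
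 u(t)=e^{\nu t\Delta}u_0-\int_0^t e^{\nu(t-s)\Delta}\,\mathbb{P}\dv(u\otimes u)(s)\,ds.
\end{equation}
This excludes the spurious solutions $u=b(t)$, $p=-b'(t)\cdot x$. The operator $e^{t\Delta}\mathbb{P}\dv$ is a convolution with a kernel satisfying
\begin{equation}\label{eq:kernel}
 |K_t(y)|\le C(|y|+\sqrt t)^{-3}.
\end{equation}
We use the following known result.

\begin{theorem}[\cite{GIM,GMS,Z,G}]\label{thm:known}
For $u_0\in\B_A$ equation \eqref{eq:mild} has a unique solution that is bounded on $[0,T]\times\R^2$ for every $T$. For $t>0$ the field $u(t)$ is smooth with bounded derivatives. One has $\|u(t)\|_\infty\le 2A$ for small $t$, and
\begin{equation}\label{eq:upper}
 \|u(t)\|_\infty\le CA\left(1+\frac{A^2t}{\nu}\right)\qquad\text{for all }t\ge0.
\end{equation}
\end{theorem}

For $u_0\in\D$ this is the classical finite energy solution, and $\|\curl u(t)\|_\infty$ is nonincreasing.

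\begin{definition}
The maximal speed reachable at time $t$ is
\[
 M_{\nu,A}(t)=\sup\{\|u(t)\|_\infty\ |\ u_0\in\B_A\}.
\]
\end{definition}

\subsection{Dependence on the initial condition}

\begin{lemma}\label{lem:cont}
If $u_0^k\to u_0$ in $\B_A$, then $u^k(t)\to u(t)$ locally uniformly, for every $t>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} we may take $\nu=1$. Fix $T$, and let the constants depend on $A$ and $T$. Put $\varrho(x)=(1+|x|)^{-1/2}$ and
\[
 D_k(t)=\|\varrho\,(u^k-u)(t)\|_\infty,\qquad E_k(t)=\|\varrho\,e^{t\Delta}(u_0^k-u_0)\|_\infty\le 2A.
\]
For fixed $t>0$ the functions $e^{t\Delta}(u_0^k-u_0)$ are bounded, equicontinuous and tend to zero pointwise. Hence $E_k(t)\to0$.

We have $\varrho(x)\le\varrho(x-y)(1+|y|)^{1/2}$. By \eqref{eq:kernel}, $\int|K_t(y)|(1+|y|)^{1/2}dy\le Ct^{-1/2}$ for $t\le T$. So \eqref{eq:mild} and \eqref{eq:upper} give
\[
 D_k(t)\le E_k(t)+C\int_0^t(t-s)^{-1/2}D_k(s)\,ds,\qquad t\le T.
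\]
By the singular Gronwall lemma \cite[Lemma 7.1.1]{H}, the same inequality holds with $E_k(s)$ in place of $D_k(s)$ and a larger constant. Dominated convergence gives $D_k(t)\to0$.
\end{proof}

\begin{lemma}\label{lem:dense}
The fields $w\in\D$ with $\|w\|_\infty<A$ are dense in $\B_A$.
\end{lemma}

\begin{proof}
Write $u_0=\nabla^\perp\psi$, where $\psi$ is $A$-Lipschitz and $\psi(0)=0$. Let $b_R(x)=A\max(R-|x|,0)$. The function $\max(-b_R,\min(\psi,b_R))$ is $A$-Lipschitz, has compact support and equals $\psi$ on $B(0,R/2)$. Mollify it, multiply it by a number slightly less than $1$, and apply $\nabla^\perp$.
\end{proof}

\subsection{Comparison with an approximate solution}

\begin{lemma}\label{lem:compare}
Let $\nu=1$, and let the domain be the plane, a torus, or a smooth bounded domain with the no-slip condition. Let $u$ be the finite energy solution of \eqref{eq:ns} with smooth data. Let $U$ be a smooth divergence-free field, rapidly decreasing or satisfying the boundary conditions, such that on $[0,T]$
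\[
 U_t+U\cdot\nabla U+\nabla P-\Delta U=f+\dv G+F,\qquad \|\nabla U\|_\infty\le\Lambda.
\]
Then $v=u-U$ satisfies, for $t\le T$,
\[
 \|v(t)\|_2^2+\int_0^t\|\nabla v\|_2^2\,ds\le e^{2\Lambda T+1}\left(\|v(0)\|_2^2+\int_0^T\left(\|G\|_2^2+T\|F\|_2^2\right)ds\right).
\]
\end{lemma}

\begin{proof}
We have $v_t+u\cdot\nabla v+v\cdot\nabla U+\nabla(p-P)-\Delta v=-\dv G-F$. Multiplying by $v$, integrating and using Young's inequality, we get
\[
 \frac{d}{dt}\|v\|_2^2+\|\nabla v\|_2^2\le\left(2\Lambda+\frac1T\right)\|v\|_2^2+\|G\|_2^2+T\|F\|_2^2.
\]
The claim follows from Gronwall's lemma.
\end{proof}

\section{Nested vortices}\label{sec:nested}

In this section $\nu\in\{0,1\}$. The construction depends on a time $T>0$, an integer $n\ge2$ and a point $c_1\in\R^2$.

\subsection{The moving coordinate frames}

For $j=1,\dots,n$ set
\[
 r_j=\frac{2T}{\pi}\,7^{-j},\qquad \Omega_j=\frac1{r_j},\qquad \beta_j=\Omega_j-\Omega_{j-1},
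\]
with $\Omega_0=0$. Thus $0<\beta_j\le1/r_j$. The center $c_1$ is at rest, and the other centers move according to
\begin{equation}\label{eq:centers}
 c_{j+1}(t)=c_j(t)+e_j(t),\qquad e_j(t)=-i\,r_j\,e^{i(t-T)/r_j}.
\end{equation}
Let $\rho_k(t,x)=i\beta_k(x-c_k(t))$ be the rigid rotation about $c_k$ with angular velocity $\beta_k$.

\begin{lemma}\label{lem:frames}
For all $t$ and $j\le n$:
\begin{itemize}
\item[(i)] $B(c_j,3r_j)\subset B(c_k,\frac32r_k)$ whenever $k<j$;
\item[(ii)] $\sum_{k<j}\rho_k=\dot c_j+i\Omega_{j-1}(x-c_j)$;
\item[(iii)] $|\dot c_j(0)|\le1$ and $\dot c_j(T)=j-1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j=k+1$, statement (i) follows from $|e_k|+3r_{k+1}=\frac{10}7r_k$. The general case follows by induction.

Since $\dot e_l=i\Omega_le_l$, we have
\[
 \sum_{k<j}i\beta_k(c_j-c_k)=\sum_{k<j}i\beta_k\sum_{k\le l<j}e_l=\sum_{l<j}i\Omega_le_l=\dot c_j.
\]
Together with $\sum_{k<j}\beta_k=\Omega_{j-1}$ this gives (ii).

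Finally,
\begin{equation}\label{eq:cdot}
 \dot c_j(t)=\sum_{l<j}e^{i(t-T)/r_l}.
\end{equation}
At $t=T$ every term equals $1$. We have $T/r_l=\frac\pi2\,7^l$ and $7^l\equiv(-1)^l\pmod4$, so at $t=0$ the terms are alternately $i$ and $-i$.
\end{proof}

\subsection{The approximate solution}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

\begin{definition}\label{def:U}
Let
\[
 V_j(y)=i\beta_j\,y\,\chi(|y|/r_j),\qquad W_j(t)=e^{\nu t\Delta}V_j,\qquad u_j(t,x)=W_j(t,x-c_j(t)).
\]
The \emph{system of nested vortices} is the field $U=u_1+\dots+u_n$.
\end{definition}

We have $V_j=\nabla^\perp\psi_j$ for a radial function $\psi_j$ supported in $B(0,3r_j)$. The heat semigroup preserves radial functions, so $W_j$ is divergence-free and has the form
\[
 W_j(t,y)=i\,g_j(t,|y|)\,y
\]
with $g_j$ real. The semigroup does not increase $L^p$ norms, hence
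\begin{equation}\label{eq:Wbounds}
 \|W_j\|_\infty\le3,\qquad \|W_j\|_2\le Cr_j,\qquad |g_j|+|\nabla W_j|\le \frac C{r_j},\qquad \|\nabla U\|_\infty\le\frac C{r_n}.
\end{equation}
Let $w_k=u_k-\rho_k$ be the deviation of the $k$-th vortex from a rigid rotation.

\begin{lemma}\label{lem:equation}
The field $U$ satisfies
\begin{equation}\label{eq:U}
 U_t+U\cdot\nabla U+\nabla P-\nu\Delta U=\dv G,\qquad G=\sum_{k<j}(w_k\otimes u_j+u_j\otimes w_k),
\end{equation}
where
\begin{equation}\label{eq:P}
 P(t,x)=-\sum_{j=1}^n\int_{|x-c_j(t)|}^\infty\left(g_j^2+2\Omega_{j-1}g_j\right)(t,s)\,s\,ds.
\end{equation}
If $\nu=0$, then $G=0$.
\end{lemma}

\begin{proof}
By definition $\partial_tu_j-\nu\Delta u_j=-\dot c_j\cdot\nabla u_j$. We expand
\[
 U\cdot\nabla U=\sum_ju_j\cdot\nabla u_j+\sum_{k<j}(u_k\cdot\nabla u_j+u_j\cdot\nabla u_k)
\]
and insert $u_k=\rho_k+w_k$ in the second sum. All these fields are divergence-free, so the terms containing $w_k$ add up to $\dv G$.

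Fix $j$ and write $y=x-c_j$. The operator $(iy)\cdot\nabla$ is the derivative in the polar angle, so $(iy)\cdot\nabla W_j=iW_j=-g_jy$. Therefore $u_j\cdot\nabla u_j=-g_j^2y$. By Lemma~\ref{lem:frames}(ii),
\begin{align*}
 \sum_{k<j}(\rho_k\cdot\nabla u_j+u_j\cdot\nabla\rho_k)
 &=\dot c_j\cdot\nabla u_j+\Omega_{j-1}\big((iy)\cdot\nabla W_j+iW_j\big)\\
 &=\dot c_j\cdot\nabla u_j-2\Omega_{j-1}g_jy.
\end{align*}
The terms $\dot c_j\cdot\nabla u_j$ cancel. The remaining radial fields $-(g_j^2+2\Omega_{j-1}g_j)y$ add up to $-\nabla P$.

If $\nu=0$, then $w_k$ vanishes on $B(c_k,2r_k)$. By Lemma~\ref{lem:frames}(i) this disc contains the support of $u_j$ for $j>k$.
\end{proof}

\begin{lemma}\label{lem:initial}
If $\nu=0$, then $\|U(t)\|_\infty\le3+\max_j|\dot c_j(t)|$. For both values of $\nu$ we have $U(0)\in\D$ and $\|U(0)\|_\infty\le4$.
\end{lemma}

\begin{proof}
Let $\nu=0$, let $x$ be in the support of $U(t)$, and let $j$ be the largest index with $x\in B(c_j,3r_j)$. At $x$ we have $u_k=\rho_k$ for $k<j$ and $u_k=0$ for $k>j$. By Lemma~\ref{lem:frames}(ii),
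\[
 |U(t,x)|\le|\dot c_j|+3r_j(\Omega_{j-1}+\beta_j)=|\dot c_j|+3.
\]
The field $U(0)$ does not depend on $\nu$, so the last claim follows from Lemma~\ref{lem:frames}(iii).
\end{proof}

\subsection{The effect of viscosity}

\begin{lemma}\label{lem:tails}
Let $\nu=1$ and $T\le r_n^2$, and put $\delta=\exp\left(-r_n^2/(128T)\right)$. Then for $0\le t\le T$
\begin{equation}\label{eq:Gbound}
 \|G(t)\|_2\le CT\delta,
\end{equation}
and for $x\in B(c_n(t),r_n)$
\begin{equation}\label{eq:core}
 \left|U(t,x)-\dot c_n(t)-\frac{i(x-c_n(t))}{r_n}\right|\le Cn\delta.
\end{equation}
\end{lemma}

\begin{proof}
For $|z|\ge r_k/4$ we have $e^{-|z|^2/4t}\le\delta\,e^{-|z|^2/8t}$. Since $\sqrt t\le r_k$, the function
\[
 h_k(z)=\Gamma_t(z)\left(5+\frac{|z|}{r_k}\right)\mathbf{1}_{\{|z|\ge r_k/4\}}
\]
satisfies $\|h_k\|_1\le C\delta$. Let $B_k=B(c_k,\frac74r_k)$. We show that $w_k$ is small inside $B_k$, and that $u_j$ with $j>k$ is small outside.

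The heat semigroup fixes linear functions, so
\[
 w_k(t,x)=\int\Gamma_t(z)\,\tilde w_k(x-c_k-z)\,dz,\qquad \tilde w_k(y)=i\beta_ky\left(\chi(|y|/r_k)-1\right).
\]
Here $|\tilde w_k(y)|\le|y|/r_k$, and $\tilde w_k=0$ on $B(0,2r_k)$. If $x\in B_k$, only $|z|\ge r_k/4$ contributes, and
\begin{equation}\label{eq:wsmall}
 |w_k(t,x)|\le\|h_k\|_1\le C\delta.
\end{equation}
By \eqref{eq:Wbounds} it follows that $\|w_k\otimes u_j\|_{L^2(B_k)}\le C\delta r_j$.

Now let $x\notin B_k$ and $j>k$. In the integral $u_j(t,x)=\int\Gamma_t(z)V_j(x-z-c_j)\,dz$ only points with $x-z\in B(c_k,\frac32r_k)$ contribute, by Lemma~\ref{lem:frames}(i). For these $|z|\ge r_k/4$ and
\[
 |w_k(t,x)|\le3+\frac{|x-c_k|}{r_k}\le5+\frac{|z|}{r_k}.
\]
Hence $|w_k||u_j|\le(h_k*|V_j|)(x-c_j)$ outside $B_k$. By Young's inequality the right-hand side has $L^2$ norm at most $C\delta r_j$. Summing over $k<j$ and using $\sum_jjr_j\le CT$, we obtain \eqref{eq:Gbound}.

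By Lemma~\ref{lem:frames}(ii), $\sum_{k\le n}\rho_k=\dot c_n+i\Omega_n(x-c_n)$. The disc $B(c_n,r_n)$ lies in every $B_k$, so \eqref{eq:core} follows from \eqref{eq:wsmall}.
\end{proof}

\section{Navier-Stokes equations on the plane}\label{sec:plane}

\subsection{Amplification at a prescribed time}

We first let the number of vortices grow with $T$:
\begin{equation}\label{eq:n}
 n=\left\lfloor\frac{\log T}{4\log7}\right\rfloor.
\end{equation}
Then $7^n\le T^{1/4}$ and $r_n\ge\frac2\pi T^{3/4}$. For large $T$ Lemma~\ref{lem:tails} applies, and
\begin{equation}\label{eq:race}
 T\,\|\nabla U\|_\infty\le CT^{1/4},\qquad \delta\le\exp\left(-T^{1/2}/320\right).
\end{equation}
Thus the smallness of the error beats the Gronwall factor in Lemma~\ref{lem:compare}.

\begin{lemma}\label{lem:amplify}
There is an absolute constant $T_0$ with the following property. Let $\nu=1$, $T\ge T_0$, and let $n$ be given by \eqref{eq:n}. Then the solution with $u_0=U(0)$ satisfies
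\[
 \|u(T)\|_\infty\ge\tfrac18\log T.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compare}, \eqref{eq:U}, \eqref{eq:Gbound} and \eqref{eq:race},
\[
 \|u(T)-U(T)\|_2^2\le CT^3\exp\left(CT^{1/4}-T^{1/2}/160\right).
\]
This tends to zero as $T\to\infty$. So for large $T$, with $B_*=B(c_n(T),r_n)$,
\begin{equation}\label{eq:close}
 \|u(T)-U(T)\|_{L^2(B_*)}\le1.
\end{equation}
By \eqref{eq:core} and Lemma~\ref{lem:frames}(iii), the average of $U(T)$ over $B_*$ differs from $n-1$ by at most $Cn\delta$. Therefore
\[
 \|u(T)\|_\infty\ge n-1-Cn\delta-\frac1{\sqrt\pi\,r_n}\ge n-2.
\]
Since $4\log7<8$, the right-hand side is at least $\frac18\log T$ for large $T$.
\end{proof}

\subsection{Reaching a prescribed average velocity}

Next we keep $n$ fixed and let the vortices become large. They then tolerate any given localized perturbation.

\begin{lemma}\label{lem:reach}
Let $\nu>0$, $w\in\D$, $\alpha\in\R^2\setminus\{0\}$ and $\varepsilon,R>0$. There exist $\tilde w\in\D$ with $\|\tilde w\|_\infty\le\varepsilon$ and a time $t>R$ such that the solution with $u_0=w+\tilde w$ satisfies
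\[
 |u(t,x)-\alpha|<\varepsilon\qquad\text{for }|x|\le R.
\]
\end{lemma}

\begin{proof}
Fix $n\ge2$ so large that $a=|\alpha|/(n-1)\le\varepsilon/4$. A rotation and the scaling \eqref{eq:scaling} reduce the problem to $\nu=1$ and $\alpha=n-1$, with perturbations of size $\|\tilde w\|_\infty\le4$ allowed. We take $\tilde w=U(0)$, with $c_1$ chosen so that $c_n(T)=0$. It suffices to find times $t=t(T)\to\infty$ such that $u(t)\to n-1$ locally uniformly as $T\to\infty$. In this proof the constants depend on $n$ and $w$, but not on $T$.

Now $r_n$ is proportional to $T$. Hence $T\|\nabla U\|_\infty\le C$ and $\delta\le e^{-T/C}$. For $v=u-U$, Lemma~\ref{lem:compare} gives
\[
 \sup_{s\le T}\|v(s)\|_2^2+\int_0^T\|\nabla v\|_2^2\,ds\le C.
\]
So there is $t\in[T-\sqrt T,T]$ with $\|\nabla v(t)\|_2^2\le CT^{-1/2}$. The maximum principle for the vorticity and \eqref{eq:Wbounds} give $\|\curl v(t)\|_\infty\le C$. By the Calder\'on-Zygmund and Gagliardo-Nirenberg inequalities, at time $t$
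\[
 \|\nabla v\|_4\le C\|\curl v\|_2^{1/2}\|\curl v\|_\infty^{1/2}\to0,\qquad
 \|v\|_\infty\le C\|v\|_2^{1/3}\|\nabla v\|_4^{2/3}\to0.
\]

By \eqref{eq:cdot} we have $|c_n(t)|\le n\sqrt T$ and $|\dot c_n(t)-(n-1)|\le n\sqrt T/r_n\to0$. Any fixed disc thus lies in $B(c_n(t),r_n)$ for large $T$, and $|x-c_n(t)|/r_n\to0$ uniformly on it. By \eqref{eq:core}, $U(t)\to n-1$ uniformly on that disc.
\end{proof}

\subsection{Main theorem about the unbounded solutions}

\begin{definition}
A solution \emph{visits all uniform flows} if for every $\alpha\in\R^2$ there are times $t_k\to\infty$ such that $u(t_k)\to\alpha$ locally uniformly.
\end{definition}

Such a solution is unbounded even at a fixed point of the plane.

\begin{theorem}\label{thm:main}
Consider \eqref{eq:ns} on $\R^2$ with $f=0$. There is an absolute constant $c>0$ such that the following holds for all $\nu>0$ and $A>0$.
\begin{itemize}
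\item[(i)] There is a smooth $u_0\in\B_A$, with all derivatives bounded, such that
\[
 \|u(t)\|_\infty\ge cA\log\left(2+\frac{A^2t}\nu\right)\qquad\text{for all }t\ge0.
\]
\item[(ii)] For $u_0$ in a residual subset of $\B_A$ the solution visits all uniform flows, and
\[
 \|u(t)\|_\infty=M_{\nu,A}(t)\ge cA\log\left(2+\frac{A^2t}\nu\right)\qquad\text{for all }t>0.
\]
\item[(iii)] For $u_0$ in a residual subset of the Banach space $C_{0,\sigma}$ the solution visits all uniform flows. In particular, there are arbitrarily small data vanishing at infinity for which $\sup_{t>0}|u(t,0)|=\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{The lower bound for $M_{\nu,A}$.} By \eqref{eq:scaling} with $a=A/4$ and Lemmas~\ref{lem:initial} and~\ref{lem:amplify},
\[
 M_{\nu,A}(t)=\frac A4\,M_{1,4}\left(\frac{A^2t}{16\nu}\right)\ge\frac A{32}\log\frac{A^2t}{16\nu}
 \qquad\text{if } A^2t\ge16\nu T_0.
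\]
Uniform flows show that $M_{\nu,A}(t)\ge A$ for all $t$. Together these give the inequality in (ii).

\emph{Generic solutions attain $M_{\nu,A}$.} Let $O_1,O_2,\dots$ be a base of nonempty open subsets of $\B_A$. Let $\mathcal{V}_m$ be the set of data having a translate in $O_m$. It is open, because translations are homeomorphisms of $\B_A$.

To see that it is dense, take a nonempty open set $O$. By Lemma~\ref{lem:dense} choose $w\in O\cap\D$ and $w'\in O_m\cap\D$. For large $|y|$ the field $w+w'(\cdot-y)$ is in $\B_A$, since the two supports are disjoint. As $|y|\to\infty$ it converges to $w$, and its translate $w(\cdot+y)+w'$ converges to $w'$. So it belongs to $O\cap\mathcal{V}_m$ for large $|y|$.

Let $u_0\in\bigcap_m\mathcal{V}_m$. Every $u_0'\in\B_A$ is a limit of translates $u_0(\cdot+y_k)$. By Lemma~\ref{lem:cont}, $u'(t,x)=\lim_k u(t,x+y_k)$ for $t>0$, so $\|u'(t)\|_\infty\le\|u(t)\|_\infty$. This proves that $\|u(t)\|_\infty=M_{\nu,A}(t)$ for all $t>0$.

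\emph{Generic solutions visit all uniform flows.} For $\alpha\in\mathbb{Q}^2\setminus\{0\}$ and an integer $m\ge1$, let $\mathcal{U}(\alpha,m)$ be the set of data such that
\[
 \max_{|x|\le m}|u(t,x)-\alpha|<\frac1m\qquad\text{for some }t>m.
\]
By Lemma~\ref{lem:cont} this condition is open in $\B_A$ and in $C_{0,\sigma}$. Lemma~\ref{lem:reach} shows that it can be achieved by an arbitrarily small perturbation, in the supremum norm, of any $w\in\D$. Hence it is dense in $C_{0,\sigma}$, and by Lemma~\ref{lem:dense} also in $\B_A$. For data in all the sets $\mathcal{U}(\alpha,m)$ the solution visits all uniform flows. This proves (ii) and (iii).

\emph{Smooth data.} By Baire's theorem there is a solution as in (ii) with $A/2$ in place of $A$. By Theorem~\ref{thm:known}, for small $t_0>0$ the field $u(t_0)$ is smooth, has bounded derivatives and belongs to $\B_A$. Taking it as the initial condition and decreasing $c$, we obtain (i).
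\end{proof}

\begin{rem}
The growth in (ii) also holds almost surely for random data whose law on $\B_A$ is translation invariant, ergodic and of full support. Indeed, each $\mathcal{V}_m$ is then invariant and has positive measure, hence full measure. Adding dummy variables gives global smooth unbounded solutions in $\R^d$ for every $d\ge3$.
\end{rem}

\subsection{Comments on the growth rate in Theorem~\ref{thm:main}}

By Theorem~\ref{thm:main} and \eqref{eq:upper},
\[
 c\log\left(2+\frac{A^2t}\nu\right)\le\frac{M_{\nu,A}(t)}A\le C\left(1+\frac{A^2t}\nu\right),
\]
and generic solutions realize $M_{\nu,A}$ exactly. We have not closed this gap. Our construction cannot give more than a logarithm, because each vortex adds one unit of speed and costs a fixed factor in scale. We also do not decide whether the vorticity of every solution tends to zero uniformly.

\section{Navier-Stokes equations on the torus with large average speed}\label{sec:torus}

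Let $\T^2=(\R/2\pi\mathbb{Z})^2$. For a smooth force with zero average, bounded with its derivatives uniformly in time, and a large non-resonant average velocity $\alpha$, the theorem of \cite{CZ} provides a solution $\alpha+o(1)$ that attracts all others exponentially. We now show that a perturbation of size $1$ can first grow to size $\log(1/\nu)$, however large $\alpha$ is.

\begin{theorem}\label{thm:torus}
For all sufficiently small $\nu>0$ there is $v_0\in\D$, supported inside $B(0,\pi)$ and with $\|v_0\|_\infty\le1$, that has the following properties.
\begin{itemize}
\item[(i)] On $\T^2$, or in any smooth bounded domain containing $B(0,\pi)$ with the no-slip condition, the unforced solution with $u_0=v_0$ satisfies
\[
 \|u(8\pi)\|_\infty\ge\frac1{32}\log\frac1\nu.
\]
\item[(ii)] Let $f=\sum_{k\ne0}f_k(t)e^{ik\cdot x}$ be smooth on $[0,\infty)\times\T^2$. Let $\theta\in\R^2$ satisfy $k\cdot\theta\ne0$ whenever $f_k\not\equiv0$. Then for $\alpha=s\theta$ and all sufficiently large $s$, the solution of \eqref{eq:ns} on $\T^2$ with $u_0=\alpha+v_0$ satisfies
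\[
 \|u(8\pi)-\alpha\|_\infty\ge\frac1{32}\log\frac1\nu.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Apply \eqref{eq:scaling} with $a=1/4$ and put $T=\pi/(2\nu)$. The viscosity becomes $1$, the disc $B(0,\pi)$ becomes $B(0,T/2)$, and the time $8\pi$ becomes $T$. We take $n$ as in \eqref{eq:n}, $c_1=0$, and the datum $U(0)$. Since $T>1/\nu$, it suffices to prove \eqref{eq:close}; the end of the proof of Lemma~\ref{lem:amplify} then applies unchanged.

We first cut off the Gaussian tails. Write $U=\nabla^\perp\Psi$, where $\Psi=\sum_j(e^{t\Delta}\psi_j)(x-c_j)$, and set
\[
 \kappa(x)=\chi(|x|/r_1-2),\qquad \tilde U=\nabla^\perp(\kappa\Psi).
\]
Then $\tilde U=U$ on $B(0,4r_1)$, and $\tilde U(0)=U(0)$. The support of $\tilde U$ lies in $B(0,5r_1)$, and $5r_1<T/2$.

The annulus $4r_1\le|x|\le5r_1$ is at distance at least $r_1$ from every disc $B(c_j,3r_j)$. The derivatives of $\psi_j$ of any fixed order are $O(T)$, and $|\dot c_j|\le n$. So the Gaussian bound used in Lemma~\ref{lem:tails} shows that on this annulus $\Psi$, $\Psi_t$, $G$, the pressure \eqref{eq:P}, and their space derivatives up to order three are at most $CT^C\delta$. Consequently
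\[
 \tilde U_t+\tilde U\cdot\nabla\tilde U+\nabla(\kappa P)-\Delta\tilde U=\dv(\kappa G)+F,
\]
where $F$ is supported in the annulus and $\|F\|_2\le CT^C\delta$. Moreover $\|\nabla\tilde U\|_\infty\le C/r_n$. By \eqref{eq:race}, the bound of Lemma~\ref{lem:compare} for $\|u(T)-\tilde U(T)\|_2^2$ is at most
\[
 CT^C\exp\left(CT^{1/4}-T^{1/2}/160\right),
\]
which is less than $1/4$ for small $\nu$. This proves (i).

For (ii) fix $\nu$ and, following \cite{CZ}, pass to the frame moving with velocity $\alpha$. In the original variables the force becomes $f(t,x+\alpha t)$. Let
\[
 \Phi(t,x)=\int_0^t(\mathbb{P}f)(\tau,x+\alpha\tau)\,d\tau.
\]
Its Fourier coefficients are $\int_0^t(\mathbb{P}f)_k(\tau)e^{is(k\cdot\theta)\tau}d\tau$. Integration by parts shows that each of them tends to zero as $s\to\infty$, uniformly for $t\le8\pi$. They are dominated by a rapidly decreasing sequence independent of $s$. Hence $\Phi\to0$ in $C([0,8\pi];C^2(\T^2))$.

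Rescale $\Phi$ as above. The field $\tilde U+\Phi$ has the right initial value. After the gradient part of $f$ is absorbed in the pressure, it satisfies the forced equation with the previous error plus
\[
 \tilde U\cdot\nabla\Phi+\Phi\cdot\nabla\tilde U+\Phi\cdot\nabla\Phi-\Delta\Phi,
\]
which tends to zero uniformly as $s\to\infty$. For large $s$, Lemma~\ref{lem:compare} again gives \eqref{eq:close} in the moving frame.
\end{proof}

\section{Euler equations}\label{sec:euler}

For $\nu=0$ the nested vortices are exact solutions with compact support, so we can place infinitely many of them side by side.

\begin{theorem}
The Euler equations on $\R^2$ have a global smooth solution with $\|u(0)\|_\infty\le4$, with bounded vorticity and with pressure $O(\log(2+|x|))$, such that for all large $t$
\[
 \tfrac18\log t\le\|u(t)\|_\infty\le C\log t.
\]
\end{theorem}

\begin{proof}
For every rational $T\ge T_0$ take the system of Definition~\ref{def:U} with $\nu=0$ and $n$ as in \eqref{eq:n}. Then $r_n\ge1$. By Lemma~\ref{lem:equation} it solves the Euler equations. Its velocity and pressure are supported in the fixed disc $B(c_1,3r_1)$, and $|P|\le Cn\le C\log T$.

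Choose these discs disjoint and locally finite, the one with parameter $T$ at distance at least $T$ from the origin. Let $u$ be the sum of all the systems. It is a smooth solution. Its pressure has the stated growth, its vorticity is bounded by \eqref{eq:Wbounds}, and $\|u(0)\|_\infty\le4$ by Lemma~\ref{lem:initial}.

The radii form a geometric sequence and are at least $1$. So \eqref{eq:cdot} and Lemma~\ref{lem:frames}(iii) give, for every system,
\[
 |\dot c_j(t)|\le1+\sum_l\min\left(2,\frac t{r_l}\right)\le C\log(2+t).
\]
By Lemma~\ref{lem:initial} this yields the upper bound. It also gives $\|u_t\|_\infty\le C\log(2+t)$, so $\|u(t)\|_\infty$ is continuous in $t$. At a rational time $T\ge T_0$ the corresponding system has velocity $n-1\ge\frac18\log T$ at its center $c_n(T)$. The lower bound follows by continuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CF} N. Crouseilles, E. Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, Asymptot. Anal. 81 (2013).

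\bibitem{CMTZ} J. Cyranka, P. B. Mucha, E. S. Titi, P. Zgliczy\'nski, \emph{Stabilizing the long-time behavior of the forced Navier-Stokes and damped Euler systems by large mean flow}, Physica D 369 (2018).

\bibitem{CZ} J. Cyranka, P. Zgliczy\'nski, \emph{Stabilizing effect of large average initial velocity in forced dissipative PDEs invariant with respect to Galilean transformations}, J. Differential Equations 261 (2016).

\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, \emph{Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher}, J. Differential Equations 354 (2023).

\bibitem{G} Th. Gallay, \emph{Infinite energy solutions of the two-dimensional Navier-Stokes equations}, Ann. Fac. Sci. Toulouse Math. (6) 26 (2017).

\bibitem{GS} Th. Gallay, S. Slijep\v{c}evi\'c, \emph{Uniform boundedness and long-time asymptotics for the two-dimensional Navier-Stokes equations in an infinite cylinder}, J. Math. Fluid Mech. 17 (2015).

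\bibitem{GIM} Y. Giga, K. Inui, S. Matsui, \emph{On the Cauchy problem for the Navier-Stokes equations with nondecaying initial data}, Quad. Mat. 4 (1999).

\bibitem{GMS} Y. Giga, S. Matsui, O. Sawada, \emph{Global existence of two-dimensional Navier-Stokes flow with nondecaying initial velocity}, J. Math. Fluid Mech. 3 (2001).

\bibitem{H} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{KKS} K. Khanin, D. Khmelev, A. Sobolevskii, \emph{On the velocities of Lagrangian minimizers}, Mosc. Math. J. 5 (2005).

\bibitem{ST} O. Sawada, Y. Taniuchi, \emph{A remark on $L^\infty$ solutions to the 2-D Navier-Stokes equations}, J. Math. Fluid Mech. 9 (2007).

\bibitem{Z} S. Zelik, \emph{Infinite energy solutions for damped Navier-Stokes equations in $\R^2$}, J. Math. Fluid Mech. 15 (2013).

\end{thebibliography}
\end{document}
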